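\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newenvironment{graybox}{\begin{tcolorbox}[colback=black!10,boxrule=0pt,arc=0pt]}{\end{tcolorbox}}
\newcommand{\cyc}{\textnormal{1vs2-\textsc{Cycle}}}
\newcommand{\Grab}{\textnormal{\textsc{Grab}}}
\newcommand{\Col}{\textnormal{\textsc{Color}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Trees}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}

\title{Massively Parallel Lower Bounds for the Lov\'asz Local Lemma\\ and Tree Coloring without Component Stability}
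\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symmetry breaking in the \emph{strictly sublinear} regime of massively parallel computation (MPC). Under the \cyc{} conjecture, Ghaffari, Kuhn and Uitto [FOCS'19] derived MPC lower bounds for the constructive Lov\'asz local lemma (LLL) and for coloring. These bounds cover only \emph{component-stable} algorithms, and Czumaj, Davies and Parter [PODC'21] showed that for some problems unstable algorithms do beat such bounds. It has remained open whether an unrestricted algorithm can solve the LLL in $O(1)$ rounds.

We show that, under the same conjecture, it cannot. Every MPC algorithm for the LLL, for sinkless orientation, or for $\Delta$-coloring needs $\Omega(\log\log^* n)$ rounds, even on forests of constant maximum degree $\Delta$ and even with arbitrary polynomial total space. To our knowledge this is the first super-constant bound for these bounded-degree problems that applies to all algorithms. It is smaller than the $\Omega(\log\log\log n)$ bound known for component-stable ones.

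We also settle the conditional complexity of the classical Cole--Vishkin problem: $3$-coloring a rooted forest takes $\Theta(\log\log^* n)$ rounds.

Both results follow from a lifting theorem, which turns lower bounds for an online labeling game on very small trees into lower bounds against arbitrary MPC algorithms.
\end{abstract}

\tableofcontents

\section{Introduction}

The Lov\'asz local lemma (LLL) says that a family of bad events can be avoided simultaneously if each has small probability $p$ and shares variables with at most $d$ others. The \emph{constructive} LLL asks for an assignment of the variables that avoids them all \cite{MT10}. It is a basic subroutine of parallel and distributed graph algorithms. Its best-known special case is \emph{sinkless orientation} \cite{BFH+16}: orient the edges of a graph of maximum degree $\Delta\ge3$ so that every vertex of degree $\Delta$ has an outgoing edge. We ask how fast such problems can be solved in the massively parallel computation (MPC) model \cite{KSV10,GSZ11}.

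\paragraph{The MPC Model:} An $n$-vertex graph is spread over machines that each hold $O(n^\delta)$ words, for a constant $\delta\in(0,1)$. In one round, every machine computes on its own data and then exchanges messages that fit in its memory. The cost of an algorithm is its number of rounds. Since we prove lower bounds, we allow any polynomial number of machines.

With polynomially many machines, a super-constant lower bound for a problem in $\mathsf{P}$ would separate $\mathsf{NC}^1$ from $\mathsf{P}$ \cite{RVW18}. Lower bounds are therefore based on the following conjecture \cite{RVW18,YV18}.

\begin{conj}[The \cyc{} Conjecture]
For every constant $\delta<1$, no randomized MPC algorithm with $O(n^\delta)$ space per machine and $\poly(n)$ machines can tell, with high probability and in $o(\log n)$ rounds, one cycle of length $2n$ from two cycles of length $n$.
\end{conj}

\paragraph{Conditional Lower Bounds for Symmetry Breaking:} Ghaffari, Kuhn and Uitto \cite{GKU19} showed how to lift lower bounds from the distributed LOCAL model to MPC under this conjecture. They obtained $\Omega(\log\log\log n)$ rounds for the LLL and sinkless orientation, and $\Omega(\log\log^* n)$ rounds for coloring with a constant number of colors. Their framework needs the algorithm to be \emph{component-stable}: its output on a connected component may not depend on the other components.

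Czumaj, Davies and Parter \cite{CDP21} revised this framework and showed that the restriction matters. For example, finding an independent set of size $\Omega(n/\Delta)$ conditionally takes $\Omega(\log\log^* n)$ rounds for stable algorithms, but $O(1)$ rounds in general. They also gave a deterministic unstable algorithm for sinkless orientation that beats the conditional bound for deterministic stable ones. More recently, Azarmehr, Behnezhad, Jayaram, \L{}\k{a}cki, Mirrokni and Zhong \cite{ABJ+24} proved a lower bound without stability for approximating metric minimum spanning trees. Their proof tracks the probability that a single edge is output, which the approximation guarantee constrains. Sinkless orientation and coloring have no objective function, and their symmetric solutions have uninformative single-edge and single-vertex marginals. This leaves the following question:

\begin{quote}\centering\itshape
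Can the LLL, or $3$-coloring of rooted forests, be solved in $O(1)$ MPC rounds\\ once component stability is dropped?
\end{quote}

\subsection{Our Contribution}

We give a negative answer for both problems. Throughout, ``needs $\Omega(f(n))$ rounds'' means that no algorithm succeeds with probability at least $2/3$ in $o(f(n))$ rounds.

\begin{graybox}
\begin{theorem}\label{thm:lll}
Fix $\Delta\ge3$ and $\delta\in(0,1)$. Under the \cyc{} conjecture, every MPC algorithm with $O(n^\delta)$ space per machine and $\poly(n)$ total space needs $\Omega(\log\log^* n)$ rounds for each of the following problems:
\begin{enumerate}
\item sinkless orientation of forests of maximum degree $\Delta$;
\item $\Delta$-coloring of forests of maximum degree $\Delta$;
\item the constructive LLL with $p\le2^{-\Delta}$ and $d\le\Delta$.
\end{enumerate}
\end{theorem}
\end{graybox}

By taking $\Delta$ to be a large constant, the third item covers the classical criterion $ep(d+1)\le1$ and every polynomial criterion $pd^{c}\le1$.

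\begin{remark}
Theorem~\ref{thm:lll} rules out constant-round algorithms, but we do not show that it is tight. For constant $\Delta$, simulating the LOCAL algorithm of \cite{GS17} solves sinkless orientation in $O(\log\log\log n)$ MPC rounds. Whether unstable algorithms can beat that bound remains open.
\end{remark}

Our second result is tight. In a rooted forest every non-root vertex is given its parent, and degrees are unrestricted.

\begin{graybox}
\begin{theorem}\label{thm:cv}
Fix $q\ge3$ and $\delta\in(0,1)$. A rooted forest can be $q$-colored in $O(\log\log^* n)$ MPC rounds with $O(n^\delta)$ space per machine and $O(n\log^* n)$ total space. Under the \cyc{} conjecture, every algorithm with this local space and $\poly(n)$ total space needs $\Omega(\log\log^* n)$ rounds.
\end{theorem}
\end{graybox}

The upper bound is the standard simulation of deterministic coin tossing \cite{CV86,GPS88}, and our contribution is the lower bound. It shows that this simulation is optimal among all algorithms, in contrast with the independent set example above.

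\subsection{Lifting from Online Labeling}

Our hardness results start from a game in which trees are built by gluing smaller trees together. A \emph{labeler} must fix the output of a vertex as soon as no further gluing can happen near it. A $(T,s)$-labeler has lookahead distance $T$ and handles trees with up to $s$ vertices; see Definition~\ref{def:labeler}. This is a component-wise variant of the online-LOCAL model \cite{AEL+23}.

\begin{graybox}
\begin{theorem}\label{thm:lift}
Let $\Pi$ be a labeling problem on forests, and let $\A$ be an MPC algorithm that solves it on $N$-vertex inputs with probability at least $2/3$, using $O(N^\delta)$ space per machine and $\poly(N)$ total space. Let $n$ be sufficiently large, let $s=\lfloor\sqrt{\log n}\rfloor$, and suppose that $\Pi$ has no $(T,s)$-labeler, where $4\le T\le s$. Then \cyc{} can be solved with high probability in
\[
O\Big((R+1)\cdot\frac{\log n}{\log T}\Big)
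\]
rounds, with $n^{\delta+o(1)}$ space per machine and $\poly(n)$ total space. Here $R$ is the maximum number of rounds of $\A$ on inputs with at most $n^2$ vertices.
\end{theorem}
\end{graybox}

The reduction treats $\A$ as a black box and assumes nothing about how its outputs on different components are related.

\section{Technical Overview}

We first describe the lifting theorem and then the two combinatorial lower bounds. The two parts are independent.

\subsection{Technical Overview of Theorem~\ref{thm:lift}}

Run $\A$ once on a forest that contains many copies of every small tree. For each tree $K$, the output defines an empirical distribution $\mu_K$ on valid labelings of $K$. An unstable algorithm may choose these distributions by looking at the whole forest. But if the vertices were renamed at random, it cannot control \emph{which} copy of $K$ receives which labeling. We take this use of random renaming from \cite{ABJ+24}, together with the plan of applying a short-range subroutine $O(\log n/\log T)$ times to solve \cyc{}.

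Suppose an edge $e$ joins trees $K_1$ and $K_2$ into $K$, and consider a pattern of labels at distance at least $T$ from $e$. Compare the probability of the pattern under $\mu_K$ with its probability under $\mu_{K_1}\times\mu_{K_2}$. If the first is never noticeably smaller, then patterns that are likely on two trees stay likely after gluing. We can then build a labeler by always choosing the most likely extension. This parallels the simulation of non-signaling distributions by online algorithms in \cite{ACD+25}. So if no labeler exists, \emph{every} valid output of $\A$ contains some pattern that reveals the presence of an edge $T$ steps away.

We use such a pattern to compose $T$ permutations. Take many copies of $K$, delete $e$ from some of them, and slice all copies into layers by distance from $e$. Between consecutive layers, reconnect the copies according to one of the permutations. The result is still a union of copies of $K$ and $K-e$, and the frequency of the pattern in the last layer tells which is which. Layer-by-layer switching of this kind appears in the locality theorem of Anderson, van Melkebeek, Schweikardt and Segoufin \cite{AMSS12}.

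The revealing pattern depends on the output, so we cannot know it in advance. As the trees are tiny, we include gadgets for all candidates in one forest and find a good candidate afterwards.

\subsection{Technical Overview of Theorems~\ref{thm:lll} and~\ref{thm:cv}}

For sinkless orientation and $\Delta$-coloring we use Marks's determinacy method \cite{Mar16}, which was brought to the LOCAL model in \cite{BCG+22}. Our argument is a finite counterpart of its hyperfinite version, due to Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJM+20}.

Two players grow a tree around a vertex $v$. One controls the branch behind the edge of color $i$, and the other controls the rest and wants $v$ to receive label $i$. If the first player can prevent this for every $i$, then $v$ has no label. If the second player can achieve it for some $i$, then two copies of her strategy give adjacent vertices the same label.

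For a quantitative bound we must limit the size of each move. The obstacle is that combining strategies shifts the limits: in both combinations, a move of one player must be legal for the opponent in another game. We therefore consider all increasing sequences of limits, and use Ramsey's theorem to find a set of limits on which the winner does not change. The resulting trees have size a tower of height $O(T)$, so $T=\Omega(\log^* n)$ is affordable.

For rooted forests a direct Ramsey argument in the style of \cite{NS95} suffices. We apply it to binomial trees, the usual hard instances for online coloring \cite{GL88}.

\section{Preliminaries}

\textbf{The MPC Model:} Vertices are named $1,\dots,n$, and the machines may share randomness. We use that sorting, and hence table lookups and counting by key, takes $O(1)$ rounds with $O(n^\delta)$ space per machine \cite{GSZ11}.

\medskip\noindent\textbf{Labeling Problems:} In a \emph{decorated} forest, each pair consisting of a vertex and an incident edge carries a symbol from a fixed finite set. Decorations encode edge colors and parent pointers, and isomorphisms must preserve them. A \emph{labeling problem} $\Pi$ consists of a class $\Trees$ of decorated trees that includes the one-vertex tree, a finite alphabet $\Sigma$, and a set of \emph{valid} labelings $V(K)\to\Sigma$ for each $K\in\Trees$. Both $\Trees$ and validity are invariant under isomorphism. An input is a forest whose components lie in $\Trees$, and the output must be valid on every component. We use two such problems.
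\begin{itemize}
\item $\Grab_\Delta$: the trees come with a proper edge coloring by $[\Delta]$, and $\Sigma=[\Delta]$. A labeling is valid if no edge of color $i$ has two endpoints that both have degree $\Delta$ and label $i$.
\item $\Col_q$: the trees are rooted, $\Sigma=[q]$, and the valid labelings are the proper colorings.
\end{itemize}

\subsection*{Pieces and Labelers}

A \emph{piece} is a tree of $\Trees$ whose vertices are marked \emph{open} or \emph{closed}, together with the history of its construction. Formally, it is an expression built by three rules.
\begin{enumerate}
\item A single open vertex is a piece.
\item \emph{Closing} an open vertex of a piece gives a piece.
\item \emph{Joining} an ordered pair of vertex-disjoint pieces, by a decorated edge between an open vertex of each, gives a piece provided that the new tree is in $\Trees$. The two endpoints stay open.
\end{enumerate}
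Vertices have no names other than their positions in the expression. We write $|P|$ for the number of vertices of $P$.

Fix $T\ge1$. A vertex of $P$ is \emph{settled} if its distance to every open vertex is at least $T$. Let $S(P)$ be the set of settled vertices. Closing a vertex can only enlarge $S(P)$. The settled vertices of a join are exactly those of its two parts, because the new edge has open endpoints.

\begin{definition}\label{def:labeler}
A \emph{$(T,s)$-labeler} for $\Pi$ assigns a labeling $\sigma_P:S(P)\to\Sigma$ to every piece $P$ with $|P|\le s$, such that
\begin{enumerate}
\item $\sigma_P$ extends the labelings of the pieces from which $P$ was built, and
\item $\sigma_P$ can be extended to a valid labeling of the tree of $P$.
\end{enumerate}
\end{definition}

\subsection*{Ramsey Numbers}

Let $r_k(\ell,c)$ be the least $M$ such that, for every $c$-coloring of the $k$-subsets of an $M$-element set, some $\ell$-subset has all its $k$-subsets of one color. We identify sets of integers with increasing tuples.

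\begin{proposition}[\cite{ER52}]\label{prop:ramsey}
For $c\ge2$ and $\ell\ge k\ge2$, we have $r_1(\ell,c)\le c\ell$ and $r_k(\ell,c)\le c^{\,r_{k-1}(\ell,c)^k}$. Hence $\log^* r_k(\ell,c)=O(k+\log^*\ell)$ for fixed $c$.
\end{proposition}

\section{The Lifting Theorem}

In this section we prove Theorem~\ref{thm:lift}. Fix $\Pi$, $\A$, $n$, $s$, $T$ and $R$ as in its statement, and let
\[
\eta=(2|\Sigma|)^{-s}.
\]
Note that $1/\eta=n^{o(1)}$. The main step is the following lemma.

\begin{lemma}\label{lem:compose}
Let $m=4n$. Given permutations $\pi_1,\dots,\pi_T$ of $\{0,\dots,m-1\}$, their composition can be computed in $O(R+1)$ rounds with probability at least $1-n^{-3}$, using $n^{\delta+o(1)}$ space per machine and $\poly(n)$ total space.
\end{lemma}

We first show that it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The input of \cyc{} has $2n$ edges, and so $m=4n$ directed edges. Let $\pi$ map $(u,v)$ to $(v,w)$, where $w$ is the neighbor of $v$ other than $u$. All orbits of $\pi$ have length $2n$ in the one-cycle case and $n$ in the two-cycle case. So it suffices to test whether $\pi^n$ is the identity.

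Write $n$ in base $B=\lfloor T/2\rfloor\ge2$. Starting from the identity $\rho$, process the digits from the most significant one, and for a digit $b$ replace $\rho$ by $\rho^B\pi^b$. This ends with $\rho=\pi^n$. Each step composes at most $T$ permutations, so after padding with identities it is one call to Lemma~\ref{lem:compose}. There are $O(\log n/\log T)$ steps.
\end{proof}

The rest of the section proves Lemma~\ref{lem:compose}.

\subsection{Profiles and Tests}

A \emph{profile} $\mu$ assigns to every $K\in\Trees$ with at most $s$ vertices a probability distribution $\mu_K$ on its valid labelings, in a way that is preserved by isomorphisms. For a partial labeling $\sigma$, we write $\mu_K(\sigma)$ for the probability that a labeling drawn from $\mu_K$ extends $\sigma$.

\begin{definition}
A \emph{test} is a triple $\theta=(K,e,\sigma)$ with the following properties. The tree $K\in\Trees$ has at most $s$ vertices. The edge $e$ of $K$ is such that both components $K_1,K_2$ of $K-e$ are in $\Trees$. The labeling $\sigma$ is defined on a set of vertices at distance at least $T$ from both endpoints of $e$. For a profile $\mu$, put
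\[
\operatorname{joint}(\theta)=\mu_K(\sigma),\qquad
\operatorname{split}(\theta)=\mu_{K_1}(\sigma|_{K_1})\cdot\mu_{K_2}(\sigma|_{K_2}).
\]
\end{definition}

We consider trees and tests up to isomorphism. There are $s^{O(s)}=n^{o(1)}$ of each, so every machine can store the full list.

\begin{claim}\label{clm:gap}
For every profile there is a test $\theta$ with $\operatorname{split}(\theta)-\operatorname{joint}(\theta)\ge\eta$.
\end{claim}

\begin{proof}
Suppose that $\mu$ has no such test. We construct a $(T,s)$-labeler, contrary to the hypothesis of Theorem~\ref{thm:lift}. Write $\mu_P$ for the distribution on the tree of a piece $P$. We define $\sigma_P$ by induction on the expression $P$, maintaining
\begin{equation}\label{eq:inv}
\mu_P(\sigma_P)\ge|\Sigma|^{-|S(P)|}\cdot2^{1-|P|}.
\end{equation}
For a single open vertex, $\sigma_P$ is empty and both sides equal $1$.

If $P$ arises by closing a vertex of $P'$, let $\sigma_P$ be a most likely extension of $\sigma_{P'}$ to $S(P)$. The tree is unchanged and there are $|\Sigma|^{|S(P)|-|S(P')|}$ extensions, so \eqref{eq:inv} is preserved.

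If $P$ arises by joining $P_1$ and $P_2$ with an edge $e$, let $\sigma_P=\sigma_{P_1}\cup\sigma_{P_2}$. The endpoints of $e$ are open, so the tree of $P$, the edge $e$ and $\sigma_P$ form a test $\theta$. By induction,
\[
\operatorname{split}(\theta)\ge|\Sigma|^{-|S(P)|}\cdot2^{2-|P|}\ge4\eta.
\]
Hence $\mu_P(\sigma_P)=\operatorname{joint}(\theta)>\operatorname{split}(\theta)-\eta\ge\operatorname{split}(\theta)/2$, which gives \eqref{eq:inv}.

The first condition of Definition~\ref{def:labeler} holds by construction. The second holds because $\mu_P(\sigma_P)>0$ and $\mu_P$ is supported on valid labelings.
\end{proof}

\subsection{The Reduction}

Let $\pi=\pi_T\circ\dots\circ\pi_1$ and $t=\lceil2048\,\eta^{-2}\ln m\rceil=n^{o(1)}$.

\paragraph{The gadget:} Fix a test $\theta=(K,e,\sigma)$ with $e=x_1x_2$, and one of the $\lceil\log m\rceil$ bit positions $r$. The \emph{layer} $\ell(v)$ of a vertex of $K$ is the minimum of $T$ and its distance to $\{x_1,x_2\}$. The layers of adjacent vertices differ by at most one, and the domain of $\sigma$ lies in layer $T$. The gadget $H_{\theta,r}$ has vertex set $V(K)\times\{0,\dots,m-1\}$. For every $a$ it has the following edges, decorated as in $K$:
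\begin{itemize}
\item $(u,a)(v,a)$, for each edge $uv\ne e$ with $\ell(u)=\ell(v)$;
\item $(u,a)(v,\pi_j(a))$, for each edge $uv$ with $\ell(u)=j-1$ and $\ell(v)=j$;
\item $(x_1,a)(x_2,a)$, if bit $r$ of $a$ is $1$.
\end{itemize}
For each $a$, consider the map
\[
\phi_a(v)=\big(v,\ \pi_{\ell(v)}\circ\dots\circ\pi_1(a)\big).
\]
The images of these maps partition the vertices of the gadget, and no edge joins two different images. The map $\phi_a$ is an isomorphism onto its image from $K$ if bit $r$ of $a$ is $1$, and from $K-e$ otherwise. On the domain of $\sigma$ we have $\phi_a(v)=(v,\pi(a))$.

\paragraph{The forest:} Let $F$ be the disjoint union of $t$ copies of every gadget $H_{\theta,r}$ and $m$ \emph{reference} copies of every tree of $\Trees$ with at most $s$ vertices. Then $F$ is an input of $\Pi$ with $N=n^{1+o(1)}$ vertices. Each edge of $F$ depends on at most one entry of one permutation, so $F$ can be built in $O(1)$ rounds.

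Rename the vertices by a uniformly random bijection $\beta:V(F)\to[N]$. To do so we sort them by random keys from $[N^5]$; the keys are distinct with probability $1-o(1)$, and we condition on this. Sort the edges of $F'=\beta(F)$, so that its representation carries no other information about $\beta$. Run $\A$ on $F'$ to obtain a labeling $L$, and give each $v\in V(F)$ the label $L(\beta(v))$.

\paragraph{The experiments:} A \emph{joint trial} for $\theta=(K,e,\sigma)$ is an isomorphism from $K$ onto a component of $F$. A \emph{split trial} is an isomorphism from $K-e$ onto two components of $F$. A trial \emph{succeeds} if the labels on its image extend $\sigma$. An \emph{experiment} consists of $t$ trials of one kind on pairwise distinct components, and its \emph{frequency} is the fraction that succeed. We use the following experiments, none of which depends on $\beta$.
\begin{enumerate}
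\item For each $\theta$, one joint and one split experiment on reference copies. Call their frequencies $J_\theta$ and $D_\theta$.
\item For each $\theta$, $r$ and $b\in\{0,\dots,m-1\}$, the experiment formed by the maps $\phi_{\pi^{-1}(b)}$ into the $t$ copies of $H_{\theta,r}$. It is joint if bit $r$ of $\pi^{-1}(b)$ is $1$, and split otherwise. Call its frequency $f_{\theta,r,b}$.
\end{enumerate}
The reduction does not know the maps in the second item. It can still compute $f_{\theta,r,b}$ in $O(1)$ rounds, because success depends only on the labels of the vertices $(v,b)$ with $v$ in the domain of $\sigma$.

\begin{claim}\label{clm:freq}
Condition on $F'$ and on a valid output $L$. There is a profile such that, with probability $1-o(1)$, every experiment for every test $\theta$ has frequency within $\eta/8$ of $\operatorname{joint}(\theta)$ if it is joint, and within $\eta/8$ of $\operatorname{split}(\theta)$ if it is split.
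\end{claim}

\begin{proof}
Let $\mu_K$ be the distribution of $L\circ\iota$, where $\iota$ is a uniformly random isomorphism from $K$ onto a component of $F'$. Since $L$ is valid, this is a profile.

The output $L$ depends on $\beta$ only through $F'$. So, under our conditioning, $\beta$ is a uniformly random isomorphism from $F$ to $F'$. Fix an experiment, and reveal $\beta$ on its at most $2t$ components, one at a time. Given the past, the next component is mapped by a uniformly random isomorphism onto a uniformly random unused component of the same isomorphism type $K'$. There are at least $m$ components of that type, and fewer than $2t$ are used. The labeling of the next component is therefore within total variation distance $2t/m$ of $\mu_{K'}$.

It follows that, given the earlier trials, each trial succeeds with probability within $4t/m$ of $\operatorname{joint}(\theta)$ or $\operatorname{split}(\theta)$, according to its kind. For large $n$ we have $4t/m\le\eta/16$. By Azuma's inequality, the frequency differs from the average of these conditional probabilities by more than $\eta/16$ with probability at most $2\exp(-t\eta^2/512)\le2m^{-4}$. A union bound over the $m^{1+o(1)}$ experiments completes the proof.
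\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compose}]
Compute all frequencies and choose a test $\theta$ that maximizes $D_\theta-J_\theta$. For each $b$ and $r$, declare bit $r$ of $\pi^{-1}(b)$ to be $1$ exactly when $f_{\theta,r,b}$ is closer to $J_\theta$ than to $D_\theta$.

With probability at least $2/3-o(1)$, the output $L$ is valid and the event of Claim~\ref{clm:freq} holds. In that case, Claim~\ref{clm:gap} gives $D_\theta-J_\theta\ge3\eta/4$. Moreover, $f_{\theta,r,b}$ is within $\eta/4$ of $J_\theta$ when the bit is $1$, and within $\eta/4$ of $D_\theta$ when it is $0$. So all bits are correct, and we obtain $\pi^{-1}$ and hence $\pi$.

Running $O(\log n)$ independent copies in parallel and taking the majority for each bit lowers the error to $n^{-3}$. Since $N=n^{1+o(1)}\le n^2$, each run of $\A$ takes at most $R$ rounds, with $n^{\delta+o(1)}$ space per machine and $\poly(n)$ total space. All other steps take $O(1)$ rounds.
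\end{proof}

We apply Theorem~\ref{thm:lift} in the following form.

\begin{corollary}\label{cor:lift}
Suppose there is a constant $C\ge1$ such that, for all $T\ge1$, the problem $\Pi$ has no $(T,s)$-labeler when $\log^*s\ge CT$. Under the \cyc{} conjecture, $\Pi$ needs $\Omega(\log\log^*n)$ rounds, for every $\delta<1$ and any polynomial total space.
\end{corollary}

\begin{proof}
For large $n$ and $s=\lfloor\sqrt{\log n}\rfloor$, we have $\log^*s\ge\log^*n-2$. So Theorem~\ref{thm:lift} applies with $T=\lfloor(\log^*n-2)/C\rfloor$. An algorithm with $o(\log\log^*N)$ rounds has $R+1=o(\log T)$, because $\log^*(n^2)\le\log^*n+1$. It would therefore solve \cyc{} in $o(\log n)$ rounds with $n^{\delta+o(1)}$ space per machine.
\end{proof}

\section{A Lower Bound for the Lov\'asz Local Lemma}

In this section we prove Theorem~\ref{thm:lll}, which follows from the next lemma.

\begin{lemma}\label{lem:grab}
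Let $\Delta\ge3$ and $T\ge1$. If $\log s\ge r_{2T+1}\big((T+1)\Delta,\,2^\Delta\big)$, then $\Grab_\Delta$ has no $(T,s)$-labeler.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
By Lemma~\ref{lem:grab}, Proposition~\ref{prop:ramsey} and Corollary~\ref{cor:lift}, the problem $\Grab_\Delta$ needs $\Omega(\log\log^*n)$ rounds. We reduce it to each of the three problems in $O(1)$ rounds, using the standard reductions of \cite{BFH+16}.

A proper vertex coloring by $[\Delta]$ is already a valid labeling. Given a sinkless orientation, label each vertex of degree $\Delta$ by the color of one of its outgoing edges, and label the other vertices arbitrarily. An edge is outgoing at only one endpoint, so this labeling is valid.

Finally, sinkless orientation is an LLL instance of size $O(n)$. There is one fair bit per edge, giving its direction. For each vertex of degree $\Delta$ there is a bad event, namely that the vertex is a sink. Each event has probability $2^{-\Delta}$ and shares variables with at most $\Delta$ others.
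\end{proof}

The rest of the section proves Lemma~\ref{lem:grab}. Suppose for a contradiction that $\sigma$ is a $(T,s)$-labeler.

\subsection{The Game}

For a color $i\in[\Delta]$ and integers $0\le x_0<x_1<\dots<x_{2T}\le\log s$, we define a game $\G_i(x)$ between two players, Inner and Outer.

A position is a piece with a distinguished vertex $v$, called the \emph{center}. Initially it is the single open vertex $v$. The \emph{outer part} of a position is the subtree reached from $v$ through its edge of color $i$, and is empty if there is no such edge. The \emph{inner part} consists of all other vertices, including $v$. The moves are, in order,
\[
\mathrm{In}_0,\ \mathrm{Out}_1,\ \mathrm{In}_1,\ \dots,\ \mathrm{Out}_T,\ \mathrm{In}_T.
\]
A move is a finite, possibly empty, sequence of operations. An operation either closes a vertex, or joins the current piece at one of its vertices to an arbitrary other piece, with the two pieces in either order. Moves must obey three rules.

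\begin{description}
\item[Territory.] The move $\mathrm{Out}_1$ begins with a join at $v$ by an edge of color $i$. All other operations of Outer take place at vertices of the outer part. Inner operates at vertices of the inner part. She never attaches an edge of color $i$ to $v$, and she closes $v$ only when it has degree $\Delta$.
\item[Depth.] After $\mathrm{In}_k$, all vertices of the inner part at distance less than $k$ from $v$ are closed. After $\mathrm{Out}_k$, the same holds for the outer part.
\item[Size.] After $\mathrm{In}_k$ the piece has at most $2^{x_{2k}}$ vertices. After $\mathrm{Out}_k$ it has at most $2^{x_{2k-1}}$.
\end{description}

A player who has no legal move loses. If all moves are made, the depth rule ensures that $v$ is settled, and Inner wins exactly when $\sigma$ gives $v$ the label $i$. The game has bounded length and perfect information, so one of the players has a winning strategy. Note that a winning strategy supplies a legal move whenever the opponent has played legally.

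Color each tuple $x$ by the set of $i\in[\Delta]$ for which Inner has a winning strategy in $\G_i(x)$. This uses at most $2^\Delta$ colors. By the assumption on $s$, there are integers
\[
0\le y_0<y_1<\dots<y_{(T+1)\Delta-1}\le\log s
\]
whose increasing $(2T+1)$-tuples all have the same color $I\subseteq[\Delta]$.

\subsection{Combining Strategies}

The next two claims contradict each other, which proves Lemma~\ref{lem:grab}.

\begin{claim}
The set $I$ is not empty.
\end{claim}

\begin{proof}
Suppose that $I=\varnothing$. For each $i\in[\Delta]$, define a tuple $x^i$ by
\[
x^i_{2k}=y_{k\Delta+i-1}\quad(0\le k\le T),\qquad
x^i_{2k-1}=y_{(k-1)\Delta+i}\quad(1\le k\le T).
\]
It is strictly increasing, so Outer has a winning strategy in $\G_i(x^i)$.

We run these $\Delta$ strategies on one piece with a common center $v$. For $k=1,\dots,T$, and for $i=1,\dots,\Delta$ within each $k$, perform \emph{step} $(k,i)$: the move $\mathrm{Out}_k$ prescribed by the $i$-th strategy. Immediately after step $(1,\Delta)$, when $v$ has degree $\Delta$, close $v$.

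The $i$-th strategy regards all operations that are not its own as moves of Inner. Thus $\mathrm{In}_k$ consists of the steps $(k,j)$ with $j>i$ and the steps $(k+1,j)$ with $j<i$, as far as these exist, together with the closing of $v$ if $k=1$. We check, by induction along the sequence of steps, that this move is legal.
\begin{itemize}
\item \emph{Territory.} Steps $(\cdot,j)$ only create and change the branch of color $j\ne i$.
\item \emph{Depth.} For $k\ge1$, at the end of $\mathrm{In}_k$ the center is closed, and every branch $j\ne i$ has had its step $(k,j)$.
\item \emph{Size.} Step $(k',j)$ leaves at most $2^{y_h}$ vertices, where $h=(k'-1)\Delta+j$. Every step up to the end of $\mathrm{In}_k$ has $h\le k\Delta+i-1$.
\end{itemize}
All $\Delta$ games therefore end in the same piece, and Outer wins each of them. So the label of $v$ differs from every $i\in[\Delta]$, which is impossible.
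\end{proof}

\begin{claim}
The set $I$ is empty.
\end{claim}

\begin{proof}
Suppose that $i\in I$. Then Inner has winning strategies in the two games
\[
\G_i(y_0,y_1,y_2,\dots,y_{2T})\qquad\text{and}\qquad\G_i(y_0,y_2,y_3,\dots,y_{2T+1}).
\]
Call the center of the first game $u$ and that of the second $v$, and denote the moves of the two strategies by $U_k$ and $V_k$.

Play $U_0$ and $V_0$ on two separate pieces. Afterwards neither center has an edge of color $i$, so both are still open. Join the two pieces by an edge $uv$ of color $i$, and continue with
\[
U_1,\ V_1,\ U_2,\ V_2,\ \dots,\ U_T,\ V_T.
\]
The inner part of each game is now the outer part of the other, so the territory rule holds when each strategy regards the other's operations as moves of Outer. We check the remaining rules by induction along the sequence.

In the game centered at $u$, the move $\mathrm{Out}_1$ is the join. It leaves at most $2^{y_0+1}\le2^{y_1}$ vertices, and its depth condition is vacuous. For $k\ge2$, the move $\mathrm{Out}_k$ is $V_{k-1}$, which leaves at most $2^{y_{2k-1}}$ vertices, as required. After it, the vertices on the side of $v$ at distance less than $k-1$ from $v$ are closed. These are exactly the outer vertices at distance less than $k$ from $u$.

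In the game centered at $v$, the move $\mathrm{Out}_k$ is $U_k$, preceded by the join if $k=1$. It leaves at most $2^{y_{2k}}$ vertices, as required. After it, the vertices on the side of $u$ at distance less than $k$ from $u$ are closed. These include all outer vertices at distance less than $k$ from $v$.

So Inner wins both games. The vertex $u$ has label $i$ after $U_T$, and it keeps that label. The vertex $v$ has label $i$ after $V_T$. Both are closed and hence have degree $\Delta$, and the edge between them has color $i$. The final piece has at most $s$ vertices, and its labeling has no valid extension. This contradicts Definition~\ref{def:labeler}.
\end{proof}

\section{A Tight Bound for Coloring Rooted Forests}

In this section we prove Theorem~\ref{thm:cv}. The lower bound rests on the following lemma.

\begin{lemma}\label{lem:color}
Let $q\ge3$, $T\ge1$ and $M=r_{T+1}(T+2,q)$. If $s\ge2^M$, then $\Col_q$ has no $(T,s)$-labeler.
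\end{lemma}

\begin{proof}
Define pieces $B_0,B_1,\dots$ as follows. To build $B_h$, start with a single open vertex, the root. For $j=0,\dots,h-1$, join a copy of $B_j$ so that its root becomes a child of the new root, and then close that child. We say that this child has \emph{rank} $j$. The piece $B_h$ has $2^h$ vertices, and its root is its only open vertex. So its settled vertices are those of depth at least $T$.

Suppose that $\sigma$ is a $(T,s)$-labeler. Given $0\le h_0<\dots<h_T<M$, start at the root of $B_{h_T}$ and descend through the children of ranks $h_{T-1},\dots,h_0$. The vertex reached has depth $T$. Let $c(h_0,\dots,h_T)$ be its label in $\sigma_{B_{h_T}}$. By the choice of $M$, there are $h_0<\dots<h_{T+1}$ with
\[
c(h_0,\dots,h_T)=c(h_1,\dots,h_{T+1}).
\]
In $B_{h_{T+1}}$, let $w$ be the vertex reached through the ranks $h_T,\dots,h_1$. Its label is $c(h_1,\dots,h_{T+1})$. The child of $w$ of rank $h_0$ lies in the copy of $B_{h_T}$ that was joined to the root. Within that copy it is reached through the ranks $h_{T-1},\dots,h_0$. Labels are preserved by later operations, so its label is $c(h_0,\dots,h_T)$. Thus two adjacent vertices have the same label, a contradiction.
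\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cv}]
The lower bound follows from Lemma~\ref{lem:color}, Proposition~\ref{prop:ramsey} and Corollary~\ref{cor:lift}.

For the upper bound, recall the $3$-coloring algorithm of \cite{CV86,GPS88}. It reduces the vertex names to six colors in $O(\log^*n)$ steps, in each of which a vertex reads only its own and its parent's color. It then removes three colors, one at a time. To remove a color, every non-root takes its parent's color and every root takes a different color from $\{1,2,3\}$. Each vertex that now has the unwanted color picks a color from $\{1,2,3\}$ that differs from its parent's current color and from its own previous one.

The final color of a vertex is thus determined by its name and those of its $O(\log^*n)$ nearest ancestors. Every vertex collects these by pointer doubling, in $O(\log\log^*n)$ steps of $O(1)$ rounds each. The lists occupy $O(n\log^*n)$ words in total.
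\end{proof}

\begin{remark}
Lemma~\ref{lem:color} uses unbounded degrees, and it has to. With maximum degree $\Delta$ and $\Delta+1$ colors, greedily coloring each vertex when it is closed gives a $(1,s)$-labeler for every $s$. In particular, Theorem~\ref{thm:lift} gives no lower bound for $3$-coloring paths or for $(\Delta+1)$-coloring.
\end{remark}

\begin{thebibliography}{AMSS12}
\small

\bibitem[ABJ+24]{ABJ+24} A.~Azarmehr, S.~Behnezhad, R.~Jayaram, J.~\L{}\k{a}cki, V.~Mirrokni, and P.~Zhong. Massively parallel minimum spanning tree in general metric spaces. arXiv preprint, 2024.

\bibitem[ACD+25]{ACD+25} A.~Akbari, X.~Coiteux-Roy, F.~d'Amore, F.~Le~Gall, H.~Lievonen, D.~Melnyk, A.~Modanese, S.~Pai, M.-O.~Renou, V.~Rozho\v{n}, and J.~Suomela. Online locality meets distributed quantum computing. In \emph{STOC}, 2025.

\bibitem[AEL+23]{AEL+23} A.~Akbari, N.~Eslami, H.~Lievonen, D.~Melnyk, J.~S\"arkij\"arvi, and J.~Suomela. Locality in online, dynamic, sequential, and distributed graph algorithms. In \emph{ICALP}, 2023.

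\bibitem[AMSS12]{AMSS12} M.~Anderson, D.~van Melkebeek, N.~Schweikardt, and L.~Segoufin. Locality from circuit lower bounds. \emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem[BCG+22]{BCG+22} S.~Brandt, Y.-J.~Chang, J.~Greb\'ik, C.~Grunau, V.~Rozho\v{n}, and Z.~Vidny\'anszky. Local problems on trees from the perspectives of distributed algorithms, finitary factors, and descriptive combinatorics. In \emph{ITCS}, 2022.

\bibitem[BFH+16]{BFH+16} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto. A lower bound for the distributed Lov\'asz local lemma. In \emph{STOC}, 2016.

\bibitem[CDP21]{CDP21} A.~Czumaj, P.~Davies, and M.~Parter. Component stability in low-space massively parallel computation. In \emph{PODC}, 2021.

\bibitem[CJM+20]{CJM+20} C.~Conley, S.~Jackson, A.~Marks, B.~Seward, and R.~Tucker-Drob. Hyperfiniteness and Borel combinatorics. \emph{J. Eur. Math. Soc.}, 22(3), 2020.

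\bibitem[CV86]{CV86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Information and Control}, 70(1), 1986.

\bibitem[ER52]{ER52} P.~Erd\H{o}s and R.~Rado. Combinatorial theorems on classifications of subsets of a given set. \emph{Proc. London Math. Soc.}, s3-2, 1952.

\bibitem[GKU19]{GKU19} M.~Ghaffari, F.~Kuhn, and J.~Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. In \emph{FOCS}, 2019.

\bibitem[GL88]{GL88} A.~Gy\'arf\'as and J.~Lehel. On-line and first fit colorings of graphs. \emph{J. Graph Theory}, 12(2), 1988.

\bibitem[GPS88]{GPS88} A.~Goldberg, S.~Plotkin, and G.~Shannon. Parallel symmetry-breaking in sparse graphs. \emph{SIAM J. Discrete Math.}, 1(4), 1988.

\bibitem[GS17]{GS17} M.~Ghaffari and H.-H.~Su. Distributed degree splitting, edge coloring, and orientations. In \emph{SODA}, 2017.

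\bibitem[GSZ11]{GSZ11} M.~Goodrich, N.~Sitchinava, and Q.~Zhang. Sorting, searching, and simulation in the MapReduce framework. In \emph{ISAAC}, 2011.

\bibitem[KSV10]{KSV10} H.~Karloff, S.~Suri, and S.~Vassilvitskii. A model of computation for MapReduce. In \emph{SODA}, 2010.

\bibitem[Mar16]{Mar16} A.~Marks. A determinacy approach to Borel combinatorics. \emph{J. Amer. Math. Soc.}, 29(2), 2016.

\bibitem[MT10]{MT10} R.~Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 57(2), 2010.

\bibitem[NS95]{NS95} M.~Naor and L.~Stockmeyer. What can be computed locally? \emph{SIAM J. Comput.}, 24(6), 1995.

\bibitem[RVW18]{RVW18} T.~Roughgarden, S.~Vassilvitskii, and J.~Wang. Shuffles and circuits (on lower bounds for modern parallel computation). \emph{J. ACM}, 65(6), 2018.

\bibitem[YV18]{YV18} G.~Yaroslavtsev and A.~Vadapalli. Massively parallel algorithms and hardness for single-linkage clustering under $\ell_p$ distances. In \emph{ICML}, 2018.

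\end{thebibliography}

\end{document}
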